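\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\SSS}{{\mathcal S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ex}{{\mathbf e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\pv}{{\rm p.v.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Densities, principal values and rectifiability in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Marstrand's density theorem holds for every norm on $\R^d$: if a measure has
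positive and finite $s$-dimensional density, computed with the balls of the norm, on a set of
positive measure, then $s$ is an integer. For smooth norms whose unit sphere has positive
curvature we also prove Preiss's theorem, that the existence of densities characterizes
rectifiability, and the theorem of Mattila and Preiss on principal values of Riesz transforms.
The Euclidean moment identities are replaced by a divergence free tensor and by a Fourier
estimate for the height of an almost flat uniform measure.
\end{abstract}

\maketitle

\section{Introduction}

Let $\|\cdot\|$ be a norm on $\R^d$ and let $B(x,r)$ denote its closed balls. For $s>0$ and a
finite Borel measure $\mu$, put
$$\Theta^{s,*}_\mu(x)=\limsup_{r\to0}\frac{\mu(B(x,r))}{r^s},\qquad
\Theta^{s}_{\mu,*}(x)=\liminf_{r\to0}\frac{\mu(B(x,r))}{r^s}.$$
When these agree, their common value is the density $\Theta^s_\mu(x)$. If the norm is $C^1$ away
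from the origin, it has a Riesz kernel and associated principal values,
$$K(x)=\frac{\nabla\|x\|}{\|x\|^{s}},\qquad
\pv R^s\mu(x)=\lim_{\ve\to0}\int_{\|x-y\|>\ve}K(x-y)\,d\mu(y).$$
For the Euclidean norm $|\cdot|$ this is the usual kernel $x/|x|^{s+1}$. A measure is
$n$-rectifiable if it is absolutely continuous with respect to the Hausdorff measure $\HH^n$ and
is carried by countably many $n$-dimensional $C^1$ submanifolds.

In the Euclidean case, the existence of either limit is known to determine the geometry of $\mu$.
Marstrand \cite{Marstrand} showed that positive and finite densities exist only for integer $s$,
and Preiss \cite{Preiss} showed that they then force rectifiability. Mattila and Preiss
\cite{MP} obtained the corresponding theorem for principal values, for measures with positive
lower and finite upper density, and Tolsa \cite{Tolsa} removed the hypothesis on the lower
density. These proofs depend on the inner product. Preiss expands $|x-y|^2$ and studies moments
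of all orders, and the flatness estimate in \cite[Section 8]{Tolsa} comes from an exact formula
for the trace of the derivative of a smoothed Riesz transform. Whether the conclusions depend on
the inner product too is a long standing question. Our first result answers it for Marstrand's
theorem.

\begin{theorem}\label{teomar}
Let $\|\cdot\|$ be any norm on $\R^d$. Suppose that $\Theta^s_\mu(x)$ exists and is positive and
finite at every point of a Borel set $E$ with $\mu(E)>0$. Then $s$ is an integer, and $\mu$ has
a flat tangent measure at $\mu$-almost every point of $E$.
\end{theorem}

As in Finsler geometry, we call $\|\cdot\|$ a \emph{Minkowski norm} if it is $C^\infty$ away
from the origin and the Hessian of $\|\cdot\|^2$ is positive definite there. Equivalently, the
unit sphere is smooth and has positive curvature. Every norm is a limit of Minkowski norms.
Our main result is Preiss's theorem for this class.

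\begin{theorem}\label{teopre}
Let $\|\cdot\|$ be a Minkowski norm on $\R^d$, let $1\le n\le d$, and let $E$ be a Borel set.
Then $\mu_{|E}$ is $n$-rectifiable if and only if $\Theta^n_\mu(x)$ exists and is positive and
finite for $\mu$-almost every $x\in E$.
\end{theorem}

The same scheme applies to principal values.

\begin{theorem}\label{teovp}
Let $\|\cdot\|$ be $C^1$ away from the origin. Suppose that at every point of a Borel set $E$
with $\mu(E)>0$ we have $0<\Theta^s_{\mu,*}(x)\le\Theta^{s,*}_\mu(x)<\infty$ and
$\pv R^s\mu(x)$ exists. Then $s$ is an integer. If $\|\cdot\|$ is a Minkowski norm, then
$\mu_{|E}$ is $s$-rectifiable.
\end{theorem}

The norm may also depend measurably on the point; see Remark \ref{remfin}.

To our knowledge, the earlier results for non-Euclidean balls concern special shapes or low
dimensions. Lorent proved the rectifiability of locally $2$-uniform measures for the maximum
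norm in $\R^3$ \cite{Lo1}, and Marstrand's theorem for polytopes when $s\le2$ \cite{Lo2}.
Del Nin and Merlo \cite{DM} proved Marstrand's theorem for all norms in the plane. Casey,
Goering, Toro and Wilson \cite{CGTW} treated densities and principal values for ellipsoids that
vary with the point, and Villa \cite{Villa} treated principal values for perturbations of the
Cauchy kernel. Finite dimensionality cannot be dispensed with. In $\ell^1$, the natural
probability measure on the purely unrectifiable Cantor set
$\{\sum_{j\ge1}\ve_j2^{-j}e_j:\ve_j\in\{0,1\}\}$ gives mass exactly $r$ to each ball of radius
$r\le1$ centered on the set.

Two limitations should be pointed out. First, we do not prove Theorem \ref{teopre} for all norms.
Our rigidity result, Main Lemma \ref{mlem}, is false for the maximum norm in the plane, since
every $1$-Lipschitz graph then carries a uniform measure. Second, Theorem \ref{teovp} retains the
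lower density hypothesis, which by \cite{Tolsa} is unnecessary in the Euclidean case.

We keep the outline of Preiss's proof: one finds a flat tangent measure, proves that measures
which are almost flat at all large scales are flat, and concludes by connectedness. Both of the
first two steps need new arguments.

For the first, we show that the gradient of a smoothed density vanishes on the support of a
suitable tangent measure. Antisymmetrizing this identity produces a divergence free matrix valued
measure. Its trace can be computed for any norm, by Euler's identity, and this gives the
dimension. We use here the well known fact that a divergence constraint makes tangent measures
invariant in certain directions; compare \cite{AM}, \cite{DR} and \cite{Merlo}.

For the second, we divide the height over an approximating plane by its size and pass to the
limit, in the manner of De Giorgi and Allard. The recent work \cite{OpenAI} on the David--Semmes
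problem does this for the Riesz transform, and there the limit solves a linear elliptic equation.
For densities the information lies in the quadratic terms, and for a non-Euclidean norm these are
hidden by much larger linear terms. The key observation is that the linear terms, tested against
a band limited function, are band limited \emph{as functions of the radius}. So they can be
filtered out. What remains has a sign, by the Brunn--Minkowski and Pr\'ekopa inequalities. No
higher moments are used, so this also gives a new proof of Preiss's theorem in the Euclidean case.

The paper is organized as follows. Section \ref{secpre} collects some facts on tangent measures.
Theorem \ref{teomar} is proved in Section \ref{secflat}. In Section \ref{secml} we reduce
Theorems \ref{teopre} and \ref{teovp} to a Main Lemma, whose proof occupies Sections
\ref{secsym}--\ref{secdecay}.

\section{Preliminaries}\label{secpre}

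We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on the norm, the dimensions and other
fixed data. The measure $\HH^n$ is normalized to be Lebesgue measure on $n$-planes. The
\emph{spectrum} of a tempered distribution is the support of its Fourier transform, with the
convention $\wh f(\xi)=\int f(a)e^{-ia\cdot\xi}\,da$.

Fix a smooth, nonincreasing, log-concave function $\vphi$ on $[0,\infty)$ that equals $1$ on
$[0,1/2]$ and $0$ on $[1,\infty)$. Set
$$v(x)=\vphi(\|x\|),\qquad G_\nu(x,r)=\frac1{r^s}\int v\Bigl(\frac{x-y}r\Bigr)\,d\nu(y).$$
The function $v$ is even and log-concave. It is $C^1$, or $C^\infty$, if the norm is so away from
the origin.

A measure $\nu$ is \emph{$s$-regular} with constant $C_0$ if $0\in\supp\nu$ and
$C_0^{-1}r^s\le\nu(B(x,r))\le C_0r^s$ for all $x\in\supp\nu$ and $r>0$. An $s$-regular measure is
called
\begin{itemize}
\item \emph{uniform} if $\nu(B(x,r))=c\,r^s$ for all $x\in\supp\nu$ and $r>0$;
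\item \emph{symmetric} if the norm is $C^1$ and $\nabla_xG_\nu(x,r)=0$ for all $x\in\supp\nu$
and $r>0$;
\item \emph{flat} if $s$ is an integer and $\nu=c\,\HH^s_{|L}$ for some $s$-plane $L$.
\end{itemize}
The $s$-regular measures with a given constant form a weakly compact family, on which weak
convergence implies local Hausdorff convergence of the supports. Hence uniformity and symmetry
pass to weak limits.

Put $\mu_{x,r}(A)=r^{-s}\mu(x+rA)$. Suppose that
\begin{equation}\label{eqdens}
0<\Theta^s_{\mu,*}(x)\le\Theta^{s,*}_\mu(x)<\infty\qquad\text{for all }x\in E,
\end{equation}
a condition that does not depend on the norm. For $x\in E$, the set $\Tan(\mu,x)$ of tangent
measures consists of the positive multiples of the weak limits of $\mu_{x,r_j}$, with $r_j\to0$.
We need three standard results; see \cite[Lemma 14.7, Theorems 14.16 and 16.7]{Mattila}.
\begin{itemize}
\item[(T1)] For $\mu$-a.e.\ $x\in E$, the weak limits of $\mu_{x,r_j}$ are $s$-regular, with a
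constant depending only on $x$.
\item[(T2)] For $\mu$-a.e.\ $x\in E$, if $\nu\in\Tan(\mu,x)$ and $y\in\supp\nu$, then
$\nu_{y,1}\in\Tan(\mu,x)$ and $\Tan(\nu,y)\subset\Tan(\mu,x)$.
\item[(T3)] (Marstrand--Mattila.) If all the tangent measures at $\mu$-a.e.\ $x\in E$ are flat,
then $\mu_{|E}$ is $s$-rectifiable.
\end{itemize}

\begin{lemma}\label{lemtan}
Assume \eqref{eqdens}. If $\Theta^s_\mu$ exists on $E$, then at $\mu$-a.e.\ point of $E$ all the
tangent measures are uniform. If the norm is $C^1$ and $\pv R^s\mu$ exists on $E$, then at
$\mu$-a.e.\ point of $E$ they are all symmetric.
\end{lemma}

\begin{proof}
Let $k\in C_c(\R^d)$ be such that $r^{-s}\int k((x-y)/r)\,d\mu(y)$ has a limit $\ell(x)$ as
$r\to0$, for each $x\in E$. By the theorems of Egorov and Lusin, almost all of $E$ is covered by
countably many compact sets $F$ on which the convergence is uniform and $\ell$ is continuous. Let
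$x$ be a $\mu$-density point of $F$, let $\nu=\lim\mu_{x,r_j}$, and let $z\in\supp\nu$. There are
$x_j\in F$ with $(x_j-x)/r_j\to z$. Passing to the limit at the points $x_j$ and the radii
$rr_j$, we get
$$\frac1{r^s}\int k\Bigl(\frac{z-y}r\Bigr)\,d\nu(y)=\ell(x)\qquad\text{for all }r>0.$$
For the first assertion, apply this to $k=f(\|\cdot\|)$, with $f$ in a countable dense subset of
$C_c([0,\infty))$. Here $\ell(x)=\Theta^s_\mu(x)\int_0^\infty f(t)\,st^{s-1}dt$. For the second,
take $k=\nabla v$. We have $r^{-s}\nabla v(x/r)=\psi(\|x\|/r)K(x)$, where
$\psi(t)=t^s\vphi'(t)$ has compact support in $(0,\infty)$. Writing $\psi$ as the integral of
$\psi'$, we find that $\ell(x)=\bigl(\int\psi'\bigr)\,\pv R^s\mu(x)=0$.
\end{proof}

\begin{remark}\label{remfin}
Suppose that densities and principal values at $x$ are computed with a norm $\|\cdot\|_x$ that is
a Borel function of $x$. In the preceding proof we may also ask that $\|\cdot\|_x$ be continuous
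on $F$. The tangent measures at $x$ are then uniform, or symmetric, for $\|\cdot\|_x$. The rest of
the paper works with one point $x$ at a time. So the three theorems hold in this setting, and in
particular on Finsler manifolds.
\end{remark}

\section{Flat tangent measures for an arbitrary norm}\label{secflat}

By Lemma \ref{lemtan}, the next result implies Theorem \ref{teomar} and the first assertion of
Theorem \ref{teovp}.

\begin{lemma}\label{lemflat}
Let $x$ be a point where {\rm (T1)} and {\rm (T2)} hold. Suppose that the measures in
$\Tan(\mu,x)$ are all uniform or all symmetric. Then $s$ is an integer and $\Tan(\mu,x)$ contains
a flat measure.
\end{lemma}

\begin{proof}
For $\nu\in\Tan(\mu,x)$, let $W(\nu)$ be the linear span of $\supp\nu$, and let
$V(\nu)\subset W(\nu)$ be the largest linear subspace whose translations preserve $\nu$. Choose
$\nu$ with $\dim W(\nu)$ minimal and, subject to this, with $\dim V(\nu)$ maximal. Write
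$W=W(\nu)$, $V=V(\nu)$ and $k=\dim V$. Tangent measures of $\nu$ are carried by $W$ and invariant
under $V$. So, by (T2),
\begin{equation}\label{eqmin}
W(\tau)=W,\quad V(\tau)=V\qquad\text{for all }y\in\supp\nu\text{ and }\tau\in\Tan(\nu,y).
\end{equation}
From now on we work in $W$. For $u\in W$, let $p(u)\in W$ be the subgradient at $u$ of
$\|\cdot\|_{|W}$ with least Euclidean length. Put $\xi(u)=\vphi'(\|u\|)\,p(u)$. This is an odd,
bounded Borel function with compact support, and $\xi(u)\cdot u=\vphi'(\|u\|)\|u\|$. Since
$\vphi'\le0$, the convexity of the norm gives
\begin{equation}\label{eqsemi}
v(u+w)\le v(u)+\xi(u)\cdot w+C|w|^2\qquad(u,w\in W).
\end{equation}

\smallskip\noindent{\bf Step 1.} \emph{For $\nu$-a.e.\ $y$ and all $r>0$,}
\begin{equation}\label{eqb}
b_r(y):=\frac1{r^s}\int\xi\Bigl(\frac{y-z}r\Bigr)\,d\nu(z)=0.
\end{equation}
If $\nu$ is symmetric this is clear, because $\xi$ is the projection of $\nabla v$ onto $W$.
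Suppose that $\nu$ is uniform, so that $G_\nu(\cdot,r)$ is constant on $\supp\nu$. Let $y$ be a
point where (T2) holds for $\nu$, and let $b=b_r(y)$. For $y'\in\supp\nu$ with $|y'-y|\le r$,
\eqref{eqsemi} yields
$$0=G_\nu(y',r)-G_\nu(y,r)\le\frac{b\cdot(y'-y)}r+\frac{C|y'-y|^2}{r^2}.$$
Hence every $\tau\in\Tan(\nu,y)$ is carried by the half-space $\{w:b\cdot w\ge0\}$. The same is
true of $\tau_{w',1}$ for each $w'\in\supp\tau$. So $b\cdot(w-w')\ge0$ for all
$w,w'\in\supp\tau$, which means that $b$ is orthogonal to $W(\tau)=W$. Thus $b=0$.

\smallskip\noindent{\bf Step 2.} \emph{A divergence free tensor.} Consider the uniformly bounded
matrices
$$A_r(y)=\frac1{r^s}\int\xi(u)\otimes u\,d\nu(z),\qquad u=\frac{y-z}r,$$
where $(\xi\otimes u)w=(u\cdot w)\,\xi$. For $\psi\in C_c^\infty(W)$, by \eqref{eqb} and the
oddness of $\xi$,
\begin{equation}\label{eqdiv}
0=\frac1{r^{s+1}}\iint\xi(u)\bigl(\psi(y)-\psi(z)\bigr)\,d\nu(z)\,d\nu(y)
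=\int A_r\nabla\psi\,d\nu+O(r).
\end{equation}
Let $A$ and $\overline G$ be weak$^*$ limits in $L^\infty(\nu)$, along a common subsequence, of
$$\frac1j\int_{e^{-2j}}^{e^{-j}}A_r\,\frac{dr}r\qquad\text{and}\qquad
\frac1j\int_{e^{-2j}}^{e^{-j}}G_\nu(\cdot,r)\,\frac{dr}r.$$
Then $\overline G\ge c>0$, and $\int A\nabla\psi\,d\nu=0$ for all $\psi$. Blowing up at a Lebesgue
point $y$ of $A$, we obtain $\int A(y)\nabla\psi\,d\tau=0$ for $\tau\in\Tan(\nu,y)$. That is,
$\tau$ is invariant in the directions of the rows of $A(y)$. By \eqref{eqmin}, these rows lie in
$V$. So if $\Pi$ is the orthogonal projection onto $V$,
\begin{equation}\label{eqrow}
A(I-\Pi)=0\qquad\nu\text{-a.e.}
\end{equation}

\smallskip\noindent{\bf Step 3.} \emph{The trace.} Differentiating $G_\nu$ with respect to $r$
gives
$$\tr A_r(y)=\frac1{r^s}\int\vphi'(\|u\|)\|u\|\,d\nu(z)=-s\,G_\nu(y,r)-r\,\partial_rG_\nu(y,r).$$
Next, $\nu=\HH^k_{|V}\times\nu'$ for some measure $\nu'$ on $V^\bot$. On each translate of $V$ the
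function $v$ is Lipschitz, and by \eqref{eqsemi} its gradient is $\Pi\xi$ almost everywhere.
Integrating by parts on these translates, we get $\tr(A_r(y)\Pi)=-k\,G_\nu(y,r)$. Therefore
$$\tr\bigl(A_r(I-\Pi)\bigr)=(k-s)\,G_\nu(\cdot,r)-r\,\partial_rG_\nu(\cdot,r).$$
Since $G_\nu$ is bounded, the average of the last term is $O(1/j)$. So \eqref{eqrow} gives
$(k-s)\overline G=0$, and $s=k$ is an integer.

Now the $k$-regularity of $\nu$ says that all balls centered on $\supp\nu'$ have $\nu'$-measure
comparable to $1$. Hence $\nu'$ is a finite sum of point masses, and the tangent measures of $\nu$
at $0$ are flat. By (T2), they belong to $\Tan(\mu,x)$.
\end{proof}

From now on $s=n$ is an integer.

\begin{lemma}\label{lemplane}
A uniform or symmetric $n$-regular measure that is carried by an $n$-plane $L$ is flat.
\end{lemma}

\begin{proof}
We have $\nu=\rho\,\HH^n_{|L}$ with $\rho$ bounded. If $\nu$ is uniform, Lebesgue's theorem shows
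that $\rho=c/\HH^n(L\cap B(0,1))$ a.e.\ on $\supp\nu$. Then $\supp\nu$ has full measure in
$L\cap B(0,r)$ for all $r$. If $\nu$ is symmetric, then \eqref{eqdiv} holds with $W=L$. At the
Lebesgue points of $\rho$ we have $A_r(y)\to-\rho(y)\bigl(\int_Lv\bigr)I$. Hence
$\int_L\rho^2\,\nabla\psi=0$ for all $\psi$, and $\rho$ is constant.
\end{proof}

\section{The Main Lemma for the proof of Theorems \ref{teopre} and \ref{teovp}}\label{secml}

In the rest of the paper $\|\cdot\|$ is a Minkowski norm. We assume that $n<d$, since for $n=d$
the finiteness of the upper density already implies rectifiability. For an affine $n$-plane $L$,
set
$$\beta_\nu(R,L)^2=\frac1{R^{n+2}}\int\dist(y,L)^2\,v(y/R)\,d\nu(y),\qquad
\ex(\nu)=\inf_L\,\sup_{R\ge1}\,R^{-1/2}\beta_\nu(R,L),$$
where $\dist$ is the Euclidean distance. We call $\ex(\nu)$ the \emph{excess} of $\nu$.

Consider the measures with $\nu(B(0,1/2))\ge C^{-1}$ and $\nu(B(0,R))\le CR^n$ for $R\ge1$. For
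them the infimum may be restricted to a compact family of planes, and on this family
$\beta_\nu(R,L)\lesssim1$ for $R\ge1$. It follows that the infimum is attained, that $\ex$ is
continuous under weak convergence, and that $\ex(\nu)=0$ exactly when $\nu$ is carried by an
$n$-plane.

\begin{mlemma}\label{mlem}
For each $C_0$ there is $\ve_0>0$ with the following property. Let $\nu$ be $n$-regular with
constant $C_0$, and either uniform or symmetric. If $\ex(\nu_{0,R})\le\ve_0$ for all $R\ge1$, then
$\nu$ is flat.
\end{mlemma}

\begin{proof}[\bf Proof of Theorems \ref{teopre} and \ref{teovp} using Main Lemma \ref{mlem}]
If $\mu_{|E}$ is $n$-rectifiable, then $\mu_{x,r}$ converges to a flat measure for $\mu$-a.e.\
$x\in E$, and so the density exists. For the remaining implications we use Preiss's connectedness
argument.

Fix $x\in E$ where (T1), (T2) and the conclusion of Lemma \ref{lemtan} hold. Take $C_0$ from (T1),
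and put $f(r)=\ex(\mu_{x,r})$. This is a continuous function of $r\in(0,1]$. By Lemma
\ref{lemflat}, there are $R_j\to0$ with $f(R_j)\to0$.

Suppose that $\limsup_{r\to0}f(r)>\delta$ for some $\delta\in(0,\ve_0]$. For large $j$, let $r_j$
be the largest $r<R_j$ with $f(r)=\delta$. The limits of $\mu_{x,R_j}$ are carried by $n$-planes,
so $R_j/r_j\to\infty$. A limit $\nu$ of $\mu_{x,r_j}$ therefore satisfies $\ex(\nu)=\delta$ and
$\ex(\nu_{0,R})\le\delta$ for all $R\ge1$. This contradicts the Main Lemma.

Thus $f(r)\to0$. By Lemma \ref{lemplane} all the tangent measures at $x$ are flat, and (T3)
applies.
\end{proof}

\section{Sections of the unit ball and the case of symmetric measures}\label{secsym}

\begin{lemma}\label{lembrunn}
Let $L$ be an $n$-plane through $0$, and let $g(x)=\int_Lv(x+a)\,d\HH^n(a)$. Then the Hessian of
$g$ at $0$ is negative definite on $L^\bot$.
\end{lemma}

\begin{proof}
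For $z\in L^\bot$, let $B_z=\{a\in L:\|a+z\|\le1\}$. If $a,a'\in B_z$, then $a+z$ and $-a'-z$ lie
in the unit ball, at Euclidean distance at least $2|z|$. Since $\|\cdot\|^2$ is uniformly convex,
their midpoint has norm at most $1-c|z|^2$. Thus $\frac12(B_z-B_z)\subset(1-c|z|^2)B_0$. By the
Brunn--Minkowski inequality, $\HH^n(B_z)\le(1-c|z|^2)\HH^n(B_0)$ for small $z$. Since
$$g(z)=-\int_{1/2}^1\vphi'(t)\,t^n\,\HH^n(B_{z/t})\,dt,$$
we get $g(z)\le g(0)-c'|z|^2$ for small $z$. As $g$ is smooth and even, the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Main Lemma \ref{mlem} for symmetric measures]
For a measure $\tau$, let $H(\tau)$ be the Hessian of $G_\tau(\cdot,1)$ at $0$. It depends
continuously on $\tau$. By compactness and Lemmas \ref{lemplane} and \ref{lembrunn}, we can choose
$\ve_0,c>0$ so that $H(\tau)$ has at least $d-n$ eigenvalues $\le-c$ whenever $\tau$ is symmetric,
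$n$-regular with constant $C_0$, and $\ex(\tau)\le\ve_0$.

Take $\tau=\nu_{0,R}$ and $y\in\supp\nu$. The gradient of $G_\tau(\cdot,1)$ vanishes at $0$ and at
$y/R$, and its second derivatives are bounded uniformly in $R$. So
$|H(\nu_{0,R})\,y|\lesssim|y|^2/R$. Any limit of $H(\nu_{0,R})$ as $R\to\infty$ thus annihilates
$\supp\nu$, and it has rank at least $d-n$. Hence $\nu$ is carried by an $n$-plane, and Lemma
\ref{lemplane} applies.
\end{proof}

\section{The key Fourier estimate}\label{secfou}

Write the points of $\R^d$ as $(a,z)\in\R^n\times\R^{d-n}$, and set
$$v_0(a)=v(a,0),\qquad v_1(a)=\partial_zv(a,0),\qquad v_2(a)=\partial_z^2v(a,0).$$
The scalar $v_0$ and the symmetric matrix $v_2$ are even, and the vector $v_1$ is odd. Let $C_1$
be such that $\supp v\subset\{|a|\le C_1\}$. By Lemma \ref{lembrunn},
$$Q:=\int v_2(a)\,da\quad\text{is negative definite.}$$
For $r\ne0$ we put $f^r(a)=|r|^{-n}f(a/r)$. If $h$ takes values in $\R^{d-n}$, then $v_1^r*h$
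denotes the scalar function $\int v_1^r(\cdot-b)\cdot h(b)\,db$. For a matrix $B$ and
$e\in\C^{d-n}$, we write $B[e]=Be\cdot\bar e$.

\begin{lemma}\label{lemfou}
Let $h:\R^n\to\R^{d-n}$ satisfy $\int_{|a|\le R}|h|^2\lesssim R^{n+3}$ for $R\ge1$. Suppose that:
\begin{itemize}
\item[(a)] $v_1^r*h=0$ for all $r>0$;
\item[(b)] for all $\lambda>0$ and all $\eta\in\SSS(\R^n)$ with spectrum in $\{|\xi|\le\lambda\}$,
the function
$$\Theta_\eta(r)=\int\eta\,h\cdot(v_2^r*h)\,da,\qquad r\in\R\setminus\{0\},$$
has spectrum in $[-C_1\lambda,C_1\lambda]$.
\end{itemize}
Then $h$ is affine.
\end{lemma}

\begin{proof}
{\bf Step 1.} \emph{The sign of the symbol.} For a unit vector $\omega\in\R^n$, let
$$F(\tau,z)=\int_{a\cdot\omega=\tau}v(a,z)\,d\HH^{n-1}(a),\qquad
f_i(\tau,\omega)=\partial_z^iF(\tau,0).$$
Then $\wh v_i(r\omega)=\int f_i(\tau,\omega)e^{-ir\tau}\,d\tau$. Call the pair $(\omega,e)$, with
$e\in\C^{d-n}$, \emph{admissible} if $\wh v_1(r\omega)\cdot e=0$ for all $r>0$. We claim that
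\begin{equation}\label{eqsign}
f_2(\tau,\omega)[e]\le0\quad\text{for all }\tau,\qquad\text{if $(\omega,e)$ is admissible.}
\end{equation}
Since $v_1$ is odd, admissibility means that $f_1(\tau,\omega)$ is orthogonal to
$\operatorname{Re}e$ and $\operatorname{Im}e$ for every $\tau$. By Pr\'ekopa's theorem
\cite{Prekopa}, $F$ is log-concave. So where $F(\tau,0)>0$ we have
$f_2\le f_1\otimes f_1/F(\tau,0)$, and \eqref{eqsign} follows. Where $F(\tau,0)=0$ we have
$f_2=0$, because all the derivatives of $v$ vanish at its zeros.

\smallskip\noindent{\bf Step 2.} \emph{Filtering in the radius.} Take an even $\psi\in\SSS(\R)$
such that $\wh\psi$ has compact support, $0\le\wh\psi\le1$, and $\wh\psi=1$ on $[-4C_1,4C_1]$.
Consider the symbol
$$A(\xi)=Q-\int\wh v_2(r\xi)\,\psi(r)\,dr
=\int f_2\Bigl(\tau,\frac\xi{|\xi|}\Bigr)\bigl(1-\wh\psi(\tau|\xi|)\bigr)\,d\tau.$$
The operator $A(D)$ is the convolution with a measure having finite moments of all orders. We have
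$A(\xi)=0$ for $|\xi|\le4$. Also $A(\xi)=Q+O(1/|\xi|)$, so there are $R_0>4$ and $c_0>0$ with
$-A(\xi)\ge c_0I$ for $|\xi|\ge R_0$.

The function $\Theta_\eta$ is continuous at $0$, with value $\int\eta\,Q[h]$, and it has polynomial
growth. If $\lambda\le3$, then (b) gives $\Theta_\eta(0)=\int\Theta_\eta\psi$, that is,
$\int\eta\,h\cdot A(D)h=0$. Hence
\begin{equation}\label{eqspec}
\text{the spectrum of }h\cdot A(D)h\text{ does not meet }\{|\xi|<3\}.
\end{equation}

Let $\delta>0$. Consider the compact set of pairs $(\xi,e)$ with $4\le|\xi|\le R_0$, $|e|=1$ and
$A(\xi)[e]\ge\delta$. By \eqref{eqsign}, $(\xi/|\xi|,e)$ is not admissible for any of them. So there
are finitely many radii $r_i$ and a constant $C_\delta$ such that the Hermitian symbol $P$ given by
$P(\xi)[e]=C_\delta\sum_i|\wh v_1(r_i\xi)\cdot e|^2$ satisfies $P(\xi)[e]\ge A(\xi)[e]$ on this
set. Then $\wt A=P-A$ satisfies
\begin{equation}\label{eqgar}
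\wt A(\xi)\ge-\delta I\ \text{ for all }\xi,\qquad \wt A(\xi)\ge c_0I\ \text{ for }|\xi|\ge R_0.
\end{equation}
Moreover $P(D)h=0$, by (a).

\smallskip\noindent{\bf Step 3.} \emph{Iteration in the frequency.} Let
$\zeta\in C^\infty_c(\{|\xi|<2\})$, with $0\le\zeta\le1$ and $\zeta=1$ for $|\xi|\le1$. For
$\kappa>0$ put $h_\kappa=h-\zeta(D/\kappa)h$. The product of $\zeta(D)h$ and $A(D)h$ has spectrum
in $\{|\xi|\ge2\}$. Also $A(D)h=A(D)h_1$ and $P(D)h_1=0$. So by \eqref{eqspec} the spectrum of
$h_1\cdot\wt A(D)h_1$ does not meet $\{|\xi|<2\}$. The hypotheses are invariant under dilations of
$h$, so in general
\begin{equation}\label{eqspec2}
\text{the spectrum of }h_\kappa\cdot\wt A(D/\kappa)h_\kappa\text{ does not meet }\{|\xi|<2\kappa\}.
\end{equation}

Let $\chi$ be the convolution of $(1+|a|)^{-n-2}$ with a nonzero, nonnegative Schwartz function
with spectrum in $\{|\xi|\le1/2\}$. Then $\chi\approx(1+|a|)^{-n-2}$ and
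$|\nabla\chi|\lesssim\chi$, so that
$$|\chi(a)-\chi(a-b)|\lesssim|b|(1+|b|)^{n+2}\chi(a-b).$$
Put $\chi_T=\chi(\cdot/T)$. If $m(D)$ is the convolution with a measure having finite moments of
all orders and $\kappa T\ge1$, Minkowski's inequality gives
\begin{equation}\label{eqcom}
\|\chi_T\,m(D/\kappa)f-m(D/\kappa)(\chi_Tf)\|_2\le\frac{C_m}{\kappa T}\,\|\chi_Tf\|_2 .
\end{equation}

Let $\kappa T\ge1$ and $g=\chi_Th_\kappa$. Let $g^+$ be the part of $g$ with frequencies
$|\xi|\ge R_0\kappa$. The spectrum of $\chi_T^2$ lies in $\{|\xi|\le\kappa\}$. So
\eqref{eqspec2}, \eqref{eqcom} and \eqref{eqgar} give
$$0=\int\chi_T^2\,h_\kappa\cdot\wt A(D/\kappa)h_\kappa
\ge c_0\|g^+\|_2^2-\Bigl(\delta+\frac{C'_\delta}{\kappa T}\Bigr)\|g\|_2^2.$$
Since $h_{R_0\kappa}=\bigl(1-\zeta(D/(R_0\kappa))\bigr)h_\kappa$, we also have, by \eqref{eqcom},
$$\|\chi_Th_{R_0\kappa}\|_2\le\|g^+\|_2+\frac C{\kappa T}\|g\|_2.$$
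The constants $R_0$ and $c_0$ do not depend on $\delta$. Fixing $\delta$ small enough, we find
$C_2\ge1$ such that
$$\|\chi_Th_{R_0\kappa}\|_2\le R_0^{-n-2}\,\|\chi_Th_\kappa\|_2\qquad\text{whenever }\kappa T\ge C_2.$$
Given $\kappa_0>0$ and a large $T$, iterate this from $\kappa\approx C_2/T$ up to $\kappa_0$. By
\eqref{eqcom}, $\|\chi_Th_\kappa\|_2\lesssim\|\chi_Th\|_2\lesssim T^{(n+3)/2}$. Therefore
$$\|\chi_Th_{\kappa_0}\|_2\lesssim(\kappa_0T)^{-n-2}\,T^{(n+3)/2}\to0\qquad\text{as }T\to\infty.$$
So $h_{\kappa_0}=0$ for every $\kappa_0$, and $h$ is a polynomial. By the growth assumption its
degree is at most $1$.
\end{proof}

\section{Decay of the excess for uniform measures}\label{secdecay}

\begin{lemma}\label{lemdecay}
For each $C_0$ there is $\ve_0>0$ such that every uniform measure $\nu$ that is $n$-regular with
constant $C_0$ and has $\ex(\nu)\le\ve_0$ satisfies $\ex(\nu_{0,1/16})\le\frac12\ex(\nu)$.
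\end{lemma}

This lemma completes the proof of Main Lemma \ref{mlem}. Indeed, it gives
$\ex(\nu)\le2^{-j}\ex(\nu_{0,16^j})\le2^{-j}\ve_0$ for all $j$, and then $\nu$ is flat by Lemma
\ref{lemplane}.

Suppose that Lemma \ref{lemdecay} fails. Then there are uniform measures $\nu_j$, $n$-regular with
constant $C_0$, such that
\begin{equation}\label{eqcontra}
0<\ve_j:=\ex(\nu_j)\to0,\qquad\ex\bigl((\nu_j)_{0,1/16}\bigr)>\ve_j/2.
\end{equation}
Let $L_j$ be a plane attaining $\ex(\nu_j)$. By regularity, $\dist(0,L_j)\to0$. Multiplying
$\nu_j$ by constants bounded above and below, we may assume that its balls have the same masses as
those of $\HH^n_{|L_j}$. We pass to subsequences without further mention.

\subsection{Coordinates and truncation}

Choose orthonormal coordinates $(a,z)$, centered at the point of $L_j$ closest to $0$, in which
$L_j=\{z=0\}$. Written in these coordinates, the norm converges smoothly to a Minkowski norm as
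$j\to\infty$. Replacing $a$ by $a-wz$, where $w$ is a fixed matrix, changes $v_1$ into
$v_1+w^T\nabla v_0$. We choose $w$ so that, for the limit norm,
\begin{equation}\label{eqmoment}
\int v_1(a)\otimes a\,da=0.
\end{equation}
We still have $|z|=\dist(\cdot,L_j)$. From now on we usually drop the index $j$. Before passing to
the limit the kernels $v_i$ depend on $j$, but they converge in $C^\infty$, and we take $C_1$
independent of $j$. By the choice of $L=L_j$,
\begin{equation}\label{eqheight}
\int_{|a|+|z|\le R}|z|^2\,d\nu\lesssim\ve^2R^{n+3}\qquad(R\ge1).
\end{equation}
Set
$$T=\ve^{-1/(n+3)},\qquad t=\ve^{1/(2n+4)}.$$
By lower regularity, a point of $\supp\nu$ with $|a|+|z|\le20T$ has
$|z|^{n+2}\lesssim\ve^2T^{n+3}=\ve$. That is,
\begin{equation}\label{eqsup}
|z|\lesssim t^2\qquad\text{on }\supp\nu\cap\{|a|+|z|\le20T\}.
\end{equation}
We claim that
\begin{equation}\label{eqweak}
\nu_{x,t}\to\HH^n_{|\R^n\times\{0\}}\ \text{ weakly, uniformly for }x=(a,0),\ |a|\le2T.
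\end{equation}
By \eqref{eqsup}, compactness and Lemma \ref{lemplane}, this convergence holds for the centers
$y\in\supp\nu$ with $|y|\le5T$. Given $x$ as in \eqref{eqweak}, let $y$ be a closest point to $x$
in $\supp\nu$, so that $|y|\le5T$. If $|x-y|>t$, the convergence at $y$ provides a point of
$\supp\nu$ within $o(t)$ of $y+t(x-y)/|x-y|$. That point would be closer to $x$. So $|x-y|\le t$,
and \eqref{eqweak} follows.

We now replace $\nu$ by
$$\wt\nu=\nu_{|\{|a|\le T,\,|z|\le T\}}+\HH^n_{|\{|a|>T,\,z=0\}}.$$
This measure satisfies \eqref{eqheight}, has $|z|\lesssim t^2$ on its support, and gives mass
$\lesssim r^n$ to every ball of radius $r$. By uniformity, for a small constant $c$,
\begin{equation}\label{equnif}
G_{\wt\nu}(x,r)=\int v_0\qquad\text{if }x=(a,z)\in\supp\wt\nu,\quad|a|\le T/2,\quad r\le cT.
\end{equation}
With $\pi(a,z)=a$, consider the following measures on $\R^n$:
$$\rho=\pi_\#\wt\nu,\qquad\sigma=\rho-da,\qquad m=\pi_\#(z\,\wt\nu).$$
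The measure $\rho$ gives mass $\lesssim r^n$ to balls of radius $r\ge t$. Put
$$\Lambda_r=v_0^r*\sigma-\frac1r\,v_1^r*m,\qquad
D_r(x)=\frac1{r^n}\int_{|a-a'|\le C_1r}|z-z'|^2\,d\wt\nu(a',z').$$
Expand $v$ in the variable $z$, and note that $v_1^r*\rho=v_1^r*\sigma$ because $v_1$ is odd. For
$x=(a,z)\in\supp\wt\nu$ and $r\ge t$ we obtain
\begin{multline}\label{eqtaylor}
G_{\wt\nu}(x,r)-\int v_0=\Lambda_r(a)+\frac1r\,z\cdot(v_1^r*\sigma)(a)\\
+\frac1{2r^2}\int v_2^r(a-a')[z-z']\,d\wt\nu(a',z')+O\Bigl(\frac{t^2}{r^3}D_r(x)\Bigr).
\end{multline}

\subsection{The projected measure}

\begin{lemma}\label{lemsigma}
There is a Schwartz norm $\|\cdot\|_*$ such that
$|\langle\sigma,\chi\rangle|\lesssim\ve\|\chi\|_*$ for all $\chi\in\SSS(\R^n)$ and all large $j$.
\end{lemma}

\begin{proof}
Let $\omega(a)=(1+|a|)^{-2n-3}$. Fix $r\in[\sqrt t,1]$ and put $F=v_0^r*\sigma$. At the points in
\eqref{equnif}, the mean value theorem gives
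$$|F(a)|\lesssim\frac1{r^{n+1}}\int_{|a-a'|\le C_1r}|z-z'|\,d\wt\nu(a',z').$$
Integrating and using \eqref{eqheight}, we get
$$\int_{|a|\le T/2}|F|\,\omega\,d\rho\lesssim\frac1r\int|z|\,\omega(a)\,d\wt\nu\lesssim\frac\ve r.$$

We wish to replace $\rho$ by Lebesgue measure here. Fix $k=4n+8$, so that $(t/r)^k\le\ve$. Let $J$
be a cube of side $t$ that meets $\{|a|\le T/4\}$. By \eqref{eqweak}, for large $j$ every
polynomial $p$ of degree less than $k$ satisfies $\int_J|p|\,da\le2\int_{2J}|p|\,d\rho$. Apply
this to a Taylor polynomial of $F$. Since $|\nabla^kF|\lesssim r^{-k}$, we obtain
$$\int_J|F|\,da\lesssim\int_{2J}|F|\,d\rho+\ve\,t^n.$$
For $|a|>T/4$ we use that $|F|\lesssim1$ and $\int_{|a|>T/4}\omega\,da\lesssim T^{-n-3}=\ve$.
Summing over a grid of cubes $J$, we conclude that
\begin{equation}\label{eqF}
\int|v_0^r*\sigma|\,\omega\,da\lesssim\ve/r\qquad(\sqrt t\le r\le1).
\end{equation}

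Let $\chi=\sum_{i\ge0}\chi_i$ be a Littlewood--Paley decomposition, where $\chi_i$ has spectrum in
$\{|\xi|\le2^i\}$. Put $r_i=c\,2^{-i}$, with $c$ so small that
$\wh v_0(r_i\xi)\ge\frac12\int v_0$ for $|\xi|\le2^{i+1}$. Then we can write
$\chi_i=v_0^{r_i}*\wt\chi_i$, where, for a suitable Schwartz norm,
$$|\chi_i|+|\wt\chi_i|\lesssim2^{-ik}\,\|\chi\|_*\,\omega.$$
By \eqref{eqF}, the terms with $r_i\ge\sqrt t$ contribute $\lesssim\ve\|\chi\|_*$ to
$\langle\sigma,\chi\rangle$. Since $\int\omega\,d|\sigma|\lesssim1$, the remaining terms contribute
$\lesssim t^{k/2}\|\chi\|_*=\ve\|\chi\|_*$.
\end{proof}

\subsection{The first order terms}

By Lemma \ref{lemsigma}, we may assume that $\sigma/\ve$ converges to a tempered distribution
$\varrho$, uniformly on bounded subsets of $\SSS$. By \eqref{eqheight} and \eqref{eqweak}, we may
also assume that
$$\rho\to da,\qquad\frac m\ve\to h\,da,\qquad\frac1{\ve^2}\,\pi_\#(z\otimes z\,\wt\nu)\to M,$$
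against rapidly decreasing continuous functions. Here, by the Cauchy--Schwarz inequality,
$h\in L^2_{loc}$ and
$$M\ge h\otimes h\,da,\qquad\tr M(\{|a|\le R\})\lesssim R^{n+3}\quad(R\ge1).$$

Fix $r>0$. The functions $\Lambda_r/\ve$ converge locally uniformly to
$v_0^r*\varrho-r^{-1}v_1^r*h$. On the other hand, by \eqref{equnif}, \eqref{eqtaylor} and Lemma
\ref{lemsigma}, the integral of $|\Lambda_r|$ with respect to $\rho$ over any fixed ball is
$O(\ve^2)$. Hence $v_0^r*\varrho=r^{-1}v_1^r*h$. The kernel $v_1$ has mean zero and satisfies
\eqref{eqmoment}, so the right side tends to $0$ in $\SSS'$ as $r\to0$. Therefore
\begin{equation}\label{eqfirst}
\varrho=0,\qquad v_1^r*h=0\quad\text{for all }r>0.
\end{equation}

\subsection{The second order terms}

Fix $\eta\in\SSS(\R^n)$ with spectrum in $\{|\xi|\le\lambda\}$, and put
$$\ell_j(r)=\frac1{\ve^2}\int\eta\,\Lambda_r\,da.$$
Integrate \eqref{eqtaylor} against $\eta(a)\,d\wt\nu(x)$. If $t\le r\le cT$, then by
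\eqref{equnif} the left side gives $O(T^{-q})$ for every $q$, which is $o(\ve^2)$. Thus
\begin{multline}\label{eqell}
-\ell_j(r)=\frac{\langle\sigma,\eta\Lambda_r\rangle}{\ve^2}
+\frac1{r\ve^2}\int\eta\,(v_1^r*\sigma)\cdot dm\\
+\frac1{2r^2\ve^2}\iint\eta(a)\,v_2^r(a-a')[z-z']\,d\wt\nu\,d\wt\nu
+O\Bigl(\frac{t^2(1+r)^{n+3}}{r^3}\Bigr)+o(1).
\end{multline}
For fixed $r$, the functions $\eta\Lambda_r/\ve$ are bounded in $\SSS$. Since $\varrho=0$, the
first two terms on the right tend to $0$. Expanding the third, we find that for each $r>0$
\begin{equation}\label{eqlim}
-2r^2\lim_j\ell_j(r)=\int\eta\,Q:dM+\int(\eta*v_2^r):dM-2\,\Theta_\eta(r),
\end{equation}
where $\Theta_\eta$ is the function in Lemma \ref{lemfou} and $B:B'=\tr(BB')$.

By Lemma \ref{lemsigma} and \eqref{eqheight}, for $1\le r\le cT$ all the terms on the right of
\eqref{eqell} are bounded by a fixed power of $r$. For $r\ge cT$ we have $|\Lambda_r|\lesssim1$
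and $\ve^{-2}\lesssim r^{2n+6}$. So there are $C$ and $q$, independent of $j$, such that
\begin{equation}\label{eqpol}
|\ell_j(r)|\le Cr^q\qquad(r\ge1).
\end{equation}

The crucial point is that $\ell_j$ stays bounded for small $r$ as well. We have
$$\ve^2\ell_j(r)=\int v_0(b)\,U(rb)\,db-\frac1r\int v_1(b)\cdot U'(rb)\,db,$$
where $U(y)=\int\eta(a+y)\,d\sigma(a)$ and $U'(y)=\int\eta(a+y)\,dm(a)$. These are bounded
functions with spectrum in $\{|\xi|\le\lambda\}$. The first integral is even in $r$ and the second
is odd. Consequently $\ell_j$ extends to an even entire function of exponential type at most
$C_1\lambda$, bounded on $\R$.

Let $a_j=\sup_{r\in\R}(1+|r|)^{-q}|\ell_j(r)|$. By the Phragm\'en--Lindel\"of principle, the
functions $\ell_j/a_j$ form a normal family. If $a_j\to\infty$ along a subsequence, then by
\eqref{eqpol} a limit of $\ell_j/a_j$ would vanish for real $|r|\ge1$ but not on all of $[-1,1]$,
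which is impossible for an entire function. So $a_j$ is bounded. Hence $\lim_j\ell_j$ is the
restriction of an even entire function $\ell$ of exponential type at most $C_1\lambda$, with
polynomial growth on $\R$. In particular, $\ell$ has spectrum in $[-C_1\lambda,C_1\lambda]$.

We draw two conclusions from \eqref{eqlim}. First, letting $r\to0$ gives
$$\int\eta\,Q:(dM-h\otimes h\,da)=0.$$
The functions $\eta$ with compact spectrum are dense in $\SSS$, the matrix $Q$ is negative
definite, and $M\ge h\otimes h\,da$. Therefore
\begin{equation}\label{eqM}
M=h\otimes h\,da.
\end{equation}
Second, $\int(\eta*v_2^r):dM=\int v_2(b):U''(rb)\,db$, where $U''(y)=\int\eta(a+y)\,dM(a)$ has
polynomial growth and spectrum in $\{|\xi|\le\lambda\}$. So this term, as a function of $r$, has
spectrum in $[-C_1\lambda,C_1\lambda]$. By \eqref{eqlim}, so does $\Theta_\eta$. Together with
\eqref{eqfirst}, this shows that $h$ satisfies the hypotheses of Lemma \ref{lemfou}. Hence $h$ is
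affine.

\subsection{End of the proof of Lemma \ref{lemdecay}}

Consider the $n$-plane $L_j'=\{z=\ve_jh(a)\}$. Every point satisfies
$$\dist\bigl((a,z),L_j'\bigr)\le(1+o(1))\,|z-\ve_jh(a)|.$$
By \eqref{eqM}, the integral of $|z/\ve_j-h(a)|^2$ with respect to $\nu_j$ over any fixed ball
tends to $0$. So for each fixed $R_1\ge1$ we have $\beta_{\nu_j}(R,L_j')=o(\ve_j)$, uniformly for
$1/16\le R\le R_1$. For $R\ge R_1$,
$$\beta_{\nu_j}(R,L_j')\le(1+o(1))\,\beta_{\nu_j}(R,L_j)+C\ve_j
\le(1+o(1))\,R^{1/2}\ve_j+C\ve_j.$$
It follows that
$$\ex\bigl((\nu_j)_{0,1/16}\bigr)\le\sup_{R\ge1/16}(16R)^{-1/2}\beta_{\nu_j}(R,L_j')
\le\Bigl(\frac14+CR_1^{-1/2}+o(1)\Bigr)\ve_j.$$
Taking first $R_1$ and then $j$ large, we contradict \eqref{eqcontra}. \qed

\end{document}
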